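\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\wt}{\widetilde}
\nc{\BC}{\mathbb C}\nc{\BP}{\mathbb P}\nc{\BZ}{\mathbb Z}\nc{\BR}{\mathbb R}
\nc{\CB}{\mathcal B}\nc{\CC}{\mathcal C}\nc{\CD}{\mathcal D}\nc{\CE}{\mathcal E}
\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}
\nc{\CM}{\mathcal M}\nc{\CN}{\mathcal N}\nc{\CO}{\mathcal O}\nc{\CQ}{\mathcal Q}
\nc{\CR}{\mathcal R}\nc{\CS}{\mathcal S}\nc{\CY}{\mathcal Y}
\nc{\fg}{\mathfrak g}\nc{\fl}{\mathfrak l}\nc{\fn}{\mathfrak n}\nc{\ft}{\mathfrak t}
\nc{\fk}{\mathfrak k}\nc{\fr}{\mathfrak r}\nc{\fa}{\mathfrak a}\nc{\fJ}{\mathfrak J}
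\nc{\hg}{\widehat{\fg}}
\nc{\crit}{{\on{crit}}}\nc{\nilp}{{\on{nilp}}}\nc{\old}{{\on{old}}}
\nc{\Fl}{{\on{Fl}}}\nc{\nOp}{{\on{Op}^{\nilp}}}
\nc{\KM}{\mathsf{KM}}\nc{\sA}{\mathsf A}
\nc{\Hom}{\on{Hom}}\nc{\RHom}{\on{RHom}}\nc{\QCoh}{\on{QCoh}}
\nc{\Spec}{\on{Spec}}\nc{\Sym}{\on{Sym}}\nc{\Av}{\on{Av}}\nc{\colim}{\on{colim}}
\nc{\md}{\text{-}\mathrm{mod}}
\nc{\ppart}{(\!(t)\!)}
\nc{\cG}{\check G}\nc{\cB}{\check B}

\begin{document}

\title[Localization on the affine flag variety]
{Localization on the affine flag variety and Noetherian modules at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\ssec{}
Fix a simply connected semi-simple group $G$ over $\BC$, and let $\hg_\crit\md$ be the abelian category of discrete modules at the critical level over the affinization of its Lie algebra. By \cite{FF}, the center that acts on these modules is the algebra of functions on the space of $\cG$-opers on the punctured disc. We will study the subcategory $\hg_\crit\md_\nilp$ on which the center acts through the closed subscheme $\nOp$ of opers with a nilpotent singularity.

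In \cite{FG}, Frenkel and Gaitsgory conjectured a description of this category in terms of D-modules on the affine flag variety $\Fl$. We prove their conjecture. We also settle the two conjectures and the question that they raised about the t-structure which enters the description.

\ssec{Localization}
Let $\CD$ be the category of critically twisted D-modules on $\Fl$. By \cite{AB}, it is linear over the stack $\CY=\check\fn/\cB$, and taking the residue of an oper defines a map $\nOp\to\CY$. The functor of global sections extends to a functor $\Gamma_{\nOp}$ from the base change of $\CD$ along this map to the renormalized derived category of $\hg_\crit\md_\nilp$.

It is shown in \cite{FG} that $\Gamma_{\nOp}$ is fully faithful, and that it is an exact equivalence between the subcategories of Iwahori-monodromic objects. Main Theorem~\ref{main loc} removes the monodromicity hypothesis: \emph{$\Gamma_{\nOp}$ is an exact equivalence.} This is Conjecture 3.6.3 of \emph{loc.\ cit.}

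\ssec{The new t-structure}
Exactness refers here to the \emph{new} t-structure on $\CD$. It is generated by those compact objects whose convolutions with all the Wakimoto sheaves $J_\mu$ are connective in the usual sense.

Main Theorem~\ref{main t} describes this t-structure by conditions on $!$-restrictions to Iwahori orbits. It shows that the t-structure commutes with extension of scalars, which is Conjecture 2.1.5 of \cite{FG}. Conjecture 2.1.4, according to which compactness is superfluous in the definition, turns out to be false. We show that it holds for all objects with finite-dimensional support.

\ssec{Finiteness}
Section 2.1.3 of \cite{FG} asks whether the new truncation functors preserve compact objects, and suggests that they do not. Bezrukavnikov and Lin \cite{BL} proved that they do so on the Iwahori-monodromic subcategory. Main Theorem~\ref{main noeth} gives a positive answer in general, and shows that the heart is locally Noetherian. It has the following consequence.

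\medskip
\noindent{\bf Corollary.} {\it Let $M$ be a finitely generated object of $\hg_\crit\md$ whose central character is an oper with a nilpotent singularity. Then every submodule of $M$ is finitely generated.}

\ssec{Relation to earlier work}
The closest earlier result is the localization theorem on the affine Grassmannian, proved by Raskin \cite{Ra1} in rank one and by Raskin and Yang \cite{RY} in general. It describes the modules supported on regular opers, which form the preimage in $\nOp$ of the zero section of $\CY$. More recently, Nam \cite{Na} has given a spectral description of the Iwahori-equivariant modules at the critical level. We do not treat regular singular opers outside $\nOp$.

Our strategy comes from \cite{RY} and from Yang's categorical version \cite{Ya} of Moy--Prasad theory \cite{MP}. One lowers the depth of an object step by step, and then uses finite-dimensional localization to reach the Iwahori level. Theorem~\ref{comparison} is a version of this method.

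Two features of the Grassmannian case are missing on $\Fl$. There the t-structure is visibly compatible with the action of $G\ppart$, and global sections are known beforehand to be right exact. We obtain the first property from Serre's vanishing theorem and a comparison of three \emph{a priori} different notions of coconnectivity. We obtain the second by applying the method to the right adjoint of global sections. Finiteness needs a further ingredient, namely descent of the Noetherian property along projective morphisms.

\ssec{Contents}
Part I contains the statements: the main theorems in Sect.~\ref{s statements}, and the comparison theorem in Sect.~\ref{s classes}. In Part II we prove the main theorems, assuming some general results on DG categories. These are established in Part III, which is independent of Part II.

\ssec{Notation}
We fix $T\subset B\subset G$ and put $d=\dim G/B$. Let $I$ be the corresponding Iwahori subgroup and $I^0$ its pro-unipotent radical. For $w$ in the affine Weyl group we write $j_w:\Fl_w\to\Fl=G\ppart/I$ for the embedding of the orbit, and $j_{w,!}$, $j_{w,*}$ for the standard and costandard objects. For a coweight $\mu$, the Wakimoto sheaf $J_\mu$ is determined by the rules $J_{\mu+\mu'}=J_\mu\star J_{\mu'}$, and $J_\lambda=j_{t^\lambda,*}$, $J_{-\lambda}=j_{t^{-\lambda},!}$ for $\lambda$ dominant.

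DG categories are presentable, functors are continuous and derived, and t-structures are compatible with filtered colimits. For an algebra $A$ we denote by $\CC_A$ the category of $A$-modules in $\CC$, with the t-structure for which the forgetful functor is exact. For an affine scheme $S$ we put $\CC_S=\CC_{\CO(S)}$. Recall that if $\CC^{\leq0}$ is generated by compact objects, then each of its objects is a filtered colimit of compact objects of $\CC^{\leq0}$.

An object is \emph{Noetherian} if all of its cohomologies are Noetherian objects of the heart. Such objects form a thick subcategory. We fix an algebraically closed extension $k'$ of $\BC$ of infinite transcendence degree. References to \cite{FG} follow the version of September 29, 2009.

\bigskip
\centerline{\bf\large Part I: Statements}

\section{The main theorems}\label{s statements}

In this section we recall what we need from \cite{FG} and formulate the results.

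\ssec{D-modules}
Let $\CD$ be the ind-completion of the bounded derived category of coherent critically twisted D-modules on $\Fl$. The twisting is integral, and we trivialize it. An object has \emph{bounded support} if it is a direct image from a closed finite union of $I$-orbits. Every compact object has bounded support.

The usual t-structure on $\CD$ will be marked by the subscript ``old''. We call $\CF\in\CD$ \emph{$J$-connective} if $\CF\star J_\mu\in\CD^{\leq0}_\old$ for all $\mu$. The connective part of the \emph{new} t-structure is generated by the compact $J$-connective objects. When no t-structure on $\CD$ is specified, the new one is meant.

The following facts are in \cite[Sects.\ 1 and 2]{FG}.
\begin{itemize}
\item[(D1)] The functors $-\star j_{w,*}$ and $-\star j_{w,!}$ preserve compactness. In the old t-structure the first is right exact, the second is left exact, and convolution with a central sheaf $Z_V$, $V\in\on{Rep}(\cG)$, is exact.
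\item[(D2)] We have $\CD^{\geq0}_\old\subset\CD^{\geq0}\subset\CD^{\geq-d}_\old$. D-modules on $G/B\subset\Fl$ lie in the new heart.
\item[(D3)] The category $\QCoh(\CY)$ acts on $\CD$. The line bundle $\CL^\mu$ acts as $-\star J_\mu$, and $V\otimes\CO_\CY$ acts as $-\star Z_V$. Flat sheaves act by exact functors.
\end{itemize}

\ssec{Modules}
Let $\KM$ and $\KM_\nilp$ be the renormalized derived categories of $\hg_\crit\md$ and $\hg_\crit\md_\nilp$, see \cite[Sect.\ 23]{FG}. Their bounded below parts are the usual ones, and the forgetful functor $\KM_\nilp\to\KM$ is exact.

The residue map $\fr:\nOp\to\CY$ is affine and faithfully flat. Set
$$\CD_\nilp=\QCoh(\nOp)\underset{\QCoh(\CY)}\otimes\CD.$$
This is the category of $\fr_*\CO$-modules in $\CD$. Its connective part is generated by the objects $\fr^*\CF$ with $\CF$ compact and connective. The functor $\fr^*$ is exact, and is faithful on the heart.

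In \cite[Sect.\ 3]{FG} one finds a functor $\Gamma_{\nOp}:\CD_\nilp\to\KM_\nilp$. The composition
$$\Gamma:\CD\to\CD_\nilp\to\KM_\nilp\to\KM$$
is the functor of global sections. Both $\Gamma$ and $\Gamma_{\nOp}$ preserve compactness. We will use these results of \cite{FG}.
\begin{itemize}
\item[(M1)] $\Gamma_{\nOp}$ is fully faithful (Main Theorem 1).
\item[(M2)] $\Gamma$ is exact on $I^0$-equivariant objects (Corollary 4.2.2). Every non-zero $I^0$-integrable object of $\hg_\crit\md_\nilp$ receives a non-zero map from one of the Verma modules $\Gamma(j_{w,!})$, with $w$ in the finite Weyl group (Sect.\ 14.2.5).
\item[(M3)] Suppose that $\Gamma_{\nOp}$ is right exact, and that every non-zero object of $\hg_\crit\md_\nilp$ receives a non-zero map from $\Gamma_{\nOp}(X)$ for some $X\in\CD_\nilp^{\leq0}$. Then $\Gamma_{\nOp}$ is an exact equivalence.
\end{itemize}
Assertion (M3) is Proposition 14.1.1 of \cite{FG}, in which we have kept the hypotheses Funct(b) and Funct(d). Of the other hypotheses, Funct(a) is (M1), and Funct(c) is verified in Sect.\ 14.2.4 without any equivariance assumption. The rest hold by construction.

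\ssec{Results}

\begin{mainthm}\label{main loc}
The functor $\Gamma_{\nOp}:\CD_\nilp\to\KM_\nilp$ is an exact equivalence. In particular, $\Gamma$ is exact, and is faithful on the heart.
\end{mainthm}

We call $w$ \emph{right-maximal} if it is the longest element of its coset $wW$, where $W$ is the finite Weyl group.

\begin{mainthm}\label{main t}\hfill

\noindent{\em(a)} An object $X$ lies in $\CD^{\geq0}$ if and only if $j_w^!(X\star J_\mu)$ is concentrated in degrees $\geq0$ for all $\mu$ and all right-maximal $w$.

\noindent{\em(b)} An object with bounded support lies in $\CD^{\leq0}$ if and only if it is $J$-connective.

\noindent{\em(c)} For any associative algebra $A$, the category $\CD_A^{\leq0}$ is generated by the compact objects of $\CD_A$ whose underlying objects are $J$-connective.

\noindent{\em(d)} There is a non-zero object $X$ of the new heart such that $X[-d]$ is $J$-connective.
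\end{mainthm}

Point (c) is Conjecture 2.1.5 of \cite{FG}. Point (d) disproves Conjecture 2.1.4 for every $G\neq1$. The shift in (d) is the largest possible, since (D2) gives $\CD^{\leq0}_\old\subset\CD^{\leq d}$.

\begin{mainthm}\label{main noeth}
Every compact object of $\CD$ is Noetherian for the new t-structure, and its truncations are compact.
\end{mainthm}

\begin{cor}\label{cor noeth}
For every $\sigma\in\nOp(\BC)$, the category $\hg_\crit\md_\sigma$ of modules with central character $\sigma$ is locally Noetherian.
\end{cor}

\section{Coconnective classes}\label{s classes}

In this section we formulate the principle that will reduce our assertions to the Iwahori level. For group actions on categories we refer to \cite{Ber,Ra2}.

\ssec{Stable classes}
Let an affine algebraic group $H$ act strongly on $\CE$. A point $g\in H(S)$, with $S$ affine, defines an automorphism of $\CE_S$. For $S=H$ and the tautological point $g$, set
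$$\sA_H(X)=g(\CO(H)\otimes X)\in\CE.$$
This is the object underlying the weak averaging of $X$, which lies in the weakly equivariant category $\CE^{H,w}$. It is a module over the ring $D_H$ of differential operators on $H$. Convolution of $X$ with a right $D_H$-module $\CK$ is $\CK\otimes_{D_H}\sA_H(X)$.

A \emph{coconnective class} is a full subcategory $\CR\subset\CE$ that contains $0$ and is closed under extensions, filtered colimits and the shift $[-1]$. It is then closed under direct sums and retracts. It also contains the totalization of any bounded complex of its objects placed in degrees $\geq0$. We write $\CR_A\subset\CE_A$ for the preimage of $\CR$.

We say that $\CR$ is \emph{$H$-stable} if
$$X\in\CR\iff\sA_H(X)\in\CR.$$
This holds if the tautological point and its inverse preserve $\CR_{\CO(H)}$.

\ssec{Moy--Prasad subgroups}\label{ss MP}
Let $\fa$ be the closed fundamental alcove. A point $x\in\fa$ grades $\fg[t,t^{-1}]$ by placing $\fg_\alpha t^i$ in degree $\alpha(x)+i$, where $\alpha$ is a root or $0$. For $r\geq0$, let $K_{x,r}$ and $K_{x,r+}$ be the subgroups of $G\ppart$ that correspond to degrees $\geq r$ and $>r$. They are normal in the parahoric $P_x=K_{x,0}\supset I$.

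The group $L_x=P_x/K_{x,0+}$ is reductive. For $r>0$ it acts linearly on the vector group $V_{x,r}=K_{x,r}/K_{x,r+}$. A point of $V_{x,r}^*$ is \emph{unstable} if the closure of its $L_x$-orbit contains $0$, and \emph{semistable} otherwise. The next two lemmas are standard, cf.\ \cite{MP,Ya}.

\begin{lem}\label{HM}
Let $r>0$ and let $\chi\in V_{x,r}^*(k')$ be unstable. Then there are $y\in\fa$, $0\leq s<r$ and $g\in P_x(k')$ such that
$$K_{x,r+}\subset K_{y,s+}\subset K_{x,r}$$
and $g\chi$ is trivial on $K_{y,s+}$. Only finitely many groups $K_{y,s+}$ arise in this way.
\end{lem}

\begin{proof}
By the Hilbert--Mumford criterion, there are $g$ and a cocharacter $\beta$ of $T$ such that $g\chi$ vanishes on the weight spaces of $V_{x,r}$ on which $\beta$ is non-negative. We can take $\beta$ to be dominant for $L_x$. For small $\epsilon>0$ the point $y=x+\epsilon\beta$ lies in $\fa$, and $K_{y,r}$ is generated by $K_{x,r+}$ and those weight spaces. Finally, $K_{y,r}=K_{y,s+}$ for $s$ slightly less than $r$.
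\end{proof}

\begin{lem}\label{induction}
Consider a property of the groups $K_{x,r+}$ that passes from a group to any larger one. Suppose that it holds for all $K_{x,0+}$. Suppose also that it holds for $K_{x,r+}$, $r>0$, whenever it holds for all $K_{y,s+}$ with $s<r$. Then it always holds.
\end{lem}

\begin{proof}
For $(x',r')$ near $(x,r)$ we have $K_{x',r'+}\supset K_{x,r+}$. So the set of pairs where the property fails is closed in $\fa\times\BR_{\geq0}$. If non-empty, it contains a pair with $r$ minimal, which is absurd.
\end{proof}

\ssec{The comparison theorem}
Let $G\ppart$ act strongly on $\CC$. For $K=K_{x,r+}$, the equivariant objects form a full subcategory $\CC^K$, on which $P_x/K$ acts. The embedding has a continuous right adjoint $\Av_*^K$. An object has \emph{finite level} if it lies in some $\CC^K$.

A coconnective class $\CR\subset\CC$ is \emph{admissible} if $\CR\cap\CC^K$ is $P_x/K$-stable for every $K=K_{x,r+}$. The map $P_x\to P_x/K$ has a section as a map of schemes. Hence $\CR$ is admissible if every $g\in P_x(S)$, for $S$ affine of finite type, preserves $\CR_S$. Intersections of admissible classes are admissible, and so are their preimages under equivariant functors.

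We say that $\CR$ is \emph{tame} if, for all $x$, all $r>0$ and all semistable $\chi\in V_{x,r}^*(k')$, it has the following property: no non-zero object of $\CR_{k'}$ is $(K_{x,r},\chi)$-equivariant.

\begin{thm}\label{comparison}
Let $\CR$ and $\CR'$ be admissible classes in $\CC$, with $\CR$ tame. If $\CR\cap\CC^{I^0}\subset\CR'$, then $\CR'$ contains every object of $\CR$ of finite level.
\end{thm}

The proof will be given in Sect.~\ref{s comparison}.

\bigskip
\centerline{\bf\large Part II: Proofs}

\section{The new t-structure and the loop group}\label{s t}

In this section we prove Main Theorem~\ref{main t}. We will place $\CD^{\geq0}$ between two admissible classes and then show that they coincide.

\ssec{The smaller class}
Let $\CR_\infty$ be the coconnective class defined by the condition in Main Theorem~\ref{main t}(a). The arguments of this subsection extend those given for equivariant objects in \cite[Lemma 15]{AB}, \cite[Sect.\ 25.3]{FG} and \cite[Sect.\ 3.2]{BL}.

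\sssec{}
An element is right-maximal if and only if it sends the finite simple roots to negative affine roots. We need three standard facts, in which $\lambda$ is dominant.
\begin{itemize}
\item[(W1)] If $w$ is right-maximal, then so is $wt^{-\lambda}$, and $\ell(wt^{-\lambda})=\ell(w)+\ell(t^\lambda)$.
\item[(W2)] For any $y$, the element $yt^{-\lambda}$ is right-maximal once $\lambda$ is deep enough in the chamber. For $y=1$ it suffices that $\lambda$ be regular.
\item[(W3)] $IyIvI\subset\bigcup_{y'\leq y}Iy'vI$.
\end{itemize}
Let $q_1,q_2$ be the projections to $\Fl$ of the space of pairs in relative position $t^\lambda$. Then
\begin{equation}\label{conv}
X\star J_\lambda=(q_2)_*q_1^!(X)[-\ell(t^\lambda)].
\end{equation}
For right-maximal $w$, (W1) shows that $q_1$ identifies $q_2^{-1}(\Fl_w)$ with $\Fl_{wt^{-\lambda}}$. Base change gives
\begin{equation}\label{restr}
j_w^!(X\star J_\lambda)\simeq q_*\,j_{wt^{-\lambda}}^!(X)[-\ell(t^\lambda)],
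\end{equation}
where $q:\Fl_{wt^{-\lambda}}\to\Fl_w$ is smooth of relative dimension $\ell(t^\lambda)$. The functor $q_*[-\ell(t^\lambda)]$ is left exact.

\begin{lem}\label{R infty}\hfill

\noindent{\em(a)} $\CD^{\geq0}_\old\subset\CR_\infty$.

\noindent{\em(b)} The class $\CR_\infty$ is admissible.

\noindent{\em(c)} An object $X\in\CD^{I^0}$ lies in $\CR_\infty$ if and only if $\Hom(j_{w,!}\star J_\mu[i],X)=0$ for all $i>0$, all $\mu$ and all right-maximal $w$.
\end{lem}

\begin{proof}
For (a), write $\mu=\lambda-\lambda'$ with $\lambda,\lambda'$ dominant. If $X\in\CD^{\geq0}_\old$, then $X\star J_{-\lambda'}\in\CD^{\geq0}_\old$ by (D1). Apply \eqref{restr} to this object.

For (b), take $X\in(\CR_\infty)_S$, $g\in P_x(S)$ and a right-maximal $w$. By (W2) there is $\lambda$ such that the $P_x$-orbit $O\supset\Fl_{wt^{-\lambda}}$ is a union of right-maximal cells. For every $\mu$, the $!$-restriction of $X\star J_\mu$ to $O$ is in degrees $\geq0$, since this holds on each cell. As $g$ acts on $S\times O$, the same is true of $gX\star J_\mu$. We restrict further to $\Fl_{wt^{-\lambda}}$ and apply \eqref{restr}.

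Point (c) holds because an $I^0$-equivariant complex on $\Fl_w$ is a sum of shifts of the constant D-module.
\end{proof}

\begin{lem}\label{uniform}
Let $Y\subset\Fl$ be a closed finite union of cells. Let $\lambda$ be a dominant coweight such that $yt^{-\lambda}$ is right-maximal whenever $\Fl_y\subset Y$. Suppose that $\CF$ is supported on $Y$ and that $\CF\star J_{-\lambda}\in\CD^{\leq0}_\old$. Then $\Hom(\CF,X[-1])=0$ for all $X\in\CR_\infty$, and $\CF$ is $J$-connective.
\end{lem}

\begin{proof}
The object $\CF'=\CF\star J_{-\lambda}$ has bounded support. So the complex
$$\RHom(\CF,X)=\RHom(\CF',X\star J_{-\lambda})$$
is a finite extension of the complexes $\RHom(\CF',(j_w)_*\CG_w)$, where $\CG_w=j_w^!(X\star J_{-\lambda})$.

If $w$ is right-maximal, this complex is in degrees $\geq0$, because $\CG_w$ is. Otherwise we rewrite it as $\RHom(\CF,(j_w)_*\CG_w\star J_\lambda)$. By (W3), the set $q_1(q_2^{-1}(Y))$ lies in a union of right-maximal cells. Hence, by \eqref{conv}, the $!$-restriction of $(j_w)_*\CG_w\star J_\lambda$ to $Y$ is zero, and the complex vanishes.

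For the last assertion, let $X'\in\CD^{\geq0}_\old$. By Lemma~\ref{R infty}(a) we can take $X=X'\star J_{-\mu}$. We obtain $\Hom(\CF\star J_\mu,X'[-1])=0$, as required.
\end{proof}

\ssec{The larger class}
We call $\CF$ \emph{weakly $I$-equivariant} if it comes from $(\CD^K)^{I/K,w}$ for some $K=K_{x,r+}$. Let $\CS$ be the collection of objects that are compact, $J$-connective and weakly $I$-equivariant. It contains $j_{w,!}\star J_\mu$ for right-maximal $w$, by (D1) and the isomorphisms $j_{w,!}\star J_{-\lambda}\simeq j_{wt^{-\lambda},!}$.

Let $\CR_\CS$ be the coconnective part of the t-structure generated by $\CS$. By Lemma~\ref{uniform},
\begin{equation}\label{sandwich}
\CR_\infty\subset\CD^{\geq0}\subset\CR_\CS.
\end{equation}

\begin{prop}\label{R S}
For the t-structure generated by $\CS$:

\noindent{\em(a)} Every $g\in P_x(S)$, with $S$ affine of finite type, acts on $\CD_S$ by an exact functor. In particular, $\CR_\CS$ is admissible.

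\noindent{\em(b)} The functors $\Av_*^K$, $K=K_{x,r+}$, are left exact.
\end{prop}

\begin{proof}
(a) It is enough to prove right exactness, since this also applies to $g^{-1}$. So we must show that $g(\CO(S)\otimes\CF)$ is connective for $\CF\in\CS$.

Put $\CB=P_x/I$ and choose an equivariant ample line bundle $\CO(1)$ on $\CB$. By weak equivariance, the translates of $\CF$ descend to an object $\CF^\natural\in\CD\otimes\QCoh(\CB)$. Its pull-back along the map $S\to\CB$ defined by $g$ is $g(\CO(S)\otimes\CF)$. The object $\CF^\natural$ is locally compact, hence compact. Since $\CB$ is smooth and proper, the objects
$$\CF_n=\Gamma(\CB,\CF^\natural(n))\in\CD$$
are compact. They are weakly $I$-equivariant, and are all supported on one $P_x$-stable closed finite union of cells $Y$.

Choose $\lambda$ for this $Y$ as in Lemma~\ref{uniform}. We have
$$\CF_n\star J_{-\lambda}=\Gamma(\CB,(\CF\star J_{-\lambda})^\natural(n)).$$
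In the old t-structure, $(\CF\star J_{-\lambda})^\natural$ is a bounded complex of coherent families of D-modules over $\CB$, placed in degrees $\leq0$. Serre's vanishing theorem holds for such families, with the usual proof. Thus $\CF_n\star J_{-\lambda}\in\CD^{\leq0}_\old$ for $n\gg0$. By Lemma~\ref{uniform}, $\CF_n\in\CS$ for $n\gg0$.

Connectivity in $\CD_S$ is local on $S$. So we may assume that $S$ maps to the affine open set $\Omega\subset\CB$ where some section of $\CO(m)$, $m>0$, does not vanish. Then
$$g(\CO(S)\otimes\CF)=\CO(S)\underset{\CO(\Omega)}\otimes\Gamma(\Omega,\CF^\natural),\qquad \Gamma(\Omega,\CF^\natural)=\underset{n}{\colim}\ \CF_{mn},$$
and this object is connective.

(b) Take $X\in\CR_\CS$ and $\CF\in\CS$. Choose $K'\subset K$ such that $\CF$ comes from $(\CD^{K'})^{I/K',w}$. Put $H=K/K'$ and $X'=\Av^{K'}_*X$. The object $\Av^K_*X$ is the de Rham complex of the $D_H$-module $\sA_H(X')$. Its terms are sums of copies of $\sA_H(X')$, placed in degrees $\geq0$. As $\CF$ is compact and weakly $H$-equivariant,
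$$\RHom(\CF,\sA_H(X'))\simeq\CO(H)\otimes\RHom(\CF,X')\simeq\CO(H)\otimes\RHom(\CF,X).$$
This complex is in degrees $\geq0$.
\end{proof}

\begin{lem}\label{D tame}
The category $\CD$ is tame.
\end{lem}

\begin{proof}
It suffices to show that a semistable $\chi$ is non-trivial on the stabilizer in $K_{x,r}$ of every point $pwI$, where $p\in P_x(k')$. Let $z$ be an interior point of the alcove $w\fa$. The group $K_{x,r}\cap wIw^{-1}$ contains every weight space of $V_{x,r}$ on which $z-x$ is non-negative. If $p^{-1}\chi$ vanished on all of them, then a cocharacter close to the ray through $z-x$ would contract it to $0$.
\end{proof}

\ssec{Proof of Main Theorem~\ref{main t}}

\sssec{Point (a)}\label{sss a}
Lemma~\ref{R infty}(c) gives $\CR_\CS\cap\CD^{I^0}\subset\CR_\infty$. By Theorem~\ref{comparison}, the objects of $\CR_\CS$ of finite level lie in $\CR_\infty$. An arbitrary $X\in\CR_\CS$ is the filtered colimit of the objects $\Av_*^KX$, which lie in $\CR_\CS$ by Proposition~\ref{R S}(b). Hence the inclusions \eqref{sandwich} are equalities.

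In particular, the new t-structure is generated by $\CS$, and Proposition~\ref{R S} applies to it. It follows that $\CD^K$ is stable under truncations. Indeed, for $X\in\CD^K$ the object $\tau^{>0}X$ is a retract of $\Av^K_*\tau^{>0}X$.

\sssec{Points (b) and (c)}
Connective objects are $J$-connective by definition. For bounded support, the converse follows from Lemma~\ref{uniform} and point (a). This proves (b).

The category $\CD_A^{\leq0}$ is generated by the objects $A\otimes\CF$, $\CF\in\CS$, which are among those named in (c). Conversely, a compact object of $\CD_A$ has bounded support. If it is $J$-connective, then it is connective by (b).

\sssec{Point (d)}
We use a variant of the colimit by which Gaitsgory \cite{Ga} constructs the semi-infinite intersection cohomology sheaf. Let $\CG$ be the irreducible constant D-module on $G/B$. Fix a regular dominant $\lambda$, and let $V^\lambda$ be the irreducible $\cG$-module of that highest weight. The surjection $V^\lambda\otimes\CO_\CY\to\CL^\lambda$ makes $\CO_\CY$ a subbundle of $\CQ=(V^\lambda)^*\otimes\CL^\lambda$. Put
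$$X=\underset{n}{\colim}\ \CQ^{\otimes n}\underset{\CO_\CY}\otimes\CG.$$
By (D2) and (D3), the terms lie in the new heart and the transition maps are monomorphisms. So $X$ is a non-zero object of the heart.

Let $\lambda'$ be regular dominant. By (W2), $t^{\lambda'}=w_0v$ with lengths adding, where $w_0\in W$ is the longest element. Since $\CG\star j_{w_0,*}\simeq\CG[d]$, we get from (D1) that
$$\CG\star J_{\lambda'}\simeq\CG\star j_{v,*}[d]\in\CD_\old^{\leq-d}.$$
The object $X\star J_\mu$ is a colimit of convolutions of $\CG\star J_{n\lambda+\mu}$ with central sheaves. The coweight $n\lambda+\mu$ is regular dominant for $n\gg0$. Hence $X\star J_\mu\in\CD^{\leq-d}_\old$ for all $\mu$. \qed

\section{The equivalence}\label{s loc}

In this section we prove Main Theorem~\ref{main loc}. The group $G\ppart$ acts strongly on $\KM$, see \cite{Ra2} or \cite[Sect.\ 3]{RY}. The functor $\Gamma$ is convolution with a Verma module, so it is equivariant. Since it preserves compactness, its right adjoint $\Gamma^R$ is continuous and equivariant. We will work only with this adjoint pair, and will not need an action on $\KM_\nilp$.

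\ssec{Modules supported on nilpotent opers}
Let $\fJ$ be the ideal of $\nOp$ in the center. Let $\CN\subset\KM^{\geq0}$ consist of the objects on whose cohomologies each element of $\fJ$ acts locally nilpotently.

The classes $\KM^{\geq0}$ and $\CN$ are admissible. Indeed, $g\in P_x(S)$ acts on modules by twisting with $\on{Ad}_g$, and this fixes the center. The computation in the next lemma is due to Chen and Kamgarpour \cite{CK}; see also \cite[Sect.\ 4]{Ya}.

\begin{lem}\label{N tame}
The class $\CN$ is tame.
\end{lem}

\begin{proof}
Suppose that a non-zero object of $\CN_{k'}$ is $(K_{x,r},\chi)$-equivariant, with $\chi$ semistable. Its lowest cohomology contains a vector $v\neq0$ on which $\on{Lie}(K_{x,r})$ acts by $\chi$.

Using the residue pairing with $dt/t$, regard $\chi$ as an element of $\fg^*\otimes k'[t,t^{-1}]$, homogeneous of degree $-r$. It is not nilpotent, since otherwise the graded Jacobson--Morozov theorem would make it unstable, see \cite{Vi}. So there is an invariant polynomial $p$ of degree $m>0$ with $p(\chi)=c\,t^{-n}$, where $c\neq0$ and $n=mr$.

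By \cite{FF}, there is a central element $\mathsf S$ of degree $n$ and of PBW order $m$, whose symbol is the coefficient of $t^{-n}$ in $p$. Write $\mathsf S$ as a sum of monomials of length at most $m$ in homogeneous elements, with the degrees increasing from left to right. The last factor of such a monomial has degree $>r$, and so kills $v$, unless the monomial consists of $m$ factors of degree $r$. Therefore $\mathsf Sv=cv$.

On the other hand, central elements of positive degree vanish on opers with regular singularity, see \cite{FG2}. Thus $\mathsf S\in\fJ$, a contradiction.
\end{proof}

\begin{prop}\label{adjoint}
Let $M\in\CN$ be of finite level.

\noindent{\em(a)} $\Gamma^R(M)\in\CD^{\geq0}$.

\noindent{\em(b)} If $\Gamma^R(M)\in\CD^{\geq1}$, then $H^0(M)=0$.
\end{prop}

\begin{proof}
By Sect.~\ref{sss a}, the class $\CD^{\geq0}$ is admissible. We apply Theorem~\ref{comparison} twice, to the pairs
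$$\CR=\CN,\qquad\CR'=(\Gamma^R)^{-1}(\CD^{\geq0})$$
and
$$\CR=\CN\cap(\Gamma^R)^{-1}(\CD^{\geq1}),\qquad\CR'=\KM^{\geq1}.$$
This reduces both assertions to the case of $I^0$-equivariant $M$.

In that case $\Gamma^R(M)$ is $I^0$-equivariant. By (M2), $\Gamma(j_{w,!}\star J_\mu)\in\KM^{\leq0}$ for right-maximal $w$. So (a) follows from Lemma~\ref{R infty}(c).

For (b), suppose that $H^0(M)\neq0$. The ideal $\fJ$ is finitely generated modulo the annihilator of any given vector. Hence $H^0(M)$ has a non-zero submodule killed by $\fJ$. By (M2) we obtain a non-zero map $\Gamma(j_{w,!})\to M$ with $w\in W$, that is, a non-zero map $j_{w,!}\to\Gamma^R(M)$. But $j_{w,!}$ lies in the new heart by (D2).
\end{proof}

\ssec{Proof of Main Theorem~\ref{main loc}}
We check the two hypotheses of (M3).

Let $\CF\in\CD^{\leq0}$ be compact, and put $M=\tau^{\geq1}\Gamma(\CF)$. Then $M[1]$ is an object of $\CN$ of finite level. By Proposition~\ref{adjoint}(a),
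$$\Hom(\Gamma(\CF),M)=\Hom(\CF,\Gamma^R(M))=0,$$
so $M=0$. The forgetful functor $\KM_\nilp\to\KM$ is exact and is conservative on bounded below objects. Therefore $\Gamma_{\nOp}(\fr^*\CF)$ is connective, and $\Gamma_{\nOp}$ is right exact.

Now take a non-zero object of $\hg_\crit\md_\nilp$, and a non-zero cyclic submodule $M$ of it. The generator is killed by some $t^n\fg[[t]]$, so $M$ has finite level. By Proposition~\ref{adjoint}, $\Gamma^R(M)$ lies in $\CD^{\geq0}$ but not in $\CD^{\geq1}$. So there is a compact $\CF\in\CD^{\leq0}$ with a non-zero map $\Gamma(\CF)\to M$.

By the previous paragraph, this is the same as a non-zero map of modules $H^0\Gamma(\CF)\to M$. Both modules belong to $\hg_\crit\md_\nilp$, so we obtain a non-zero map $\Gamma_{\nOp}(\fr^*\CF)\to M$ in $\KM_\nilp$. It remains non-zero after composition with the inclusion of $M$ into the given module. \qed

\section{Finiteness}\label{s noeth}

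In this section we prove Main Theorem~\ref{main noeth} and its corollary. We will apply Lemma~\ref{induction} to the following property of $K=K_{x,r+}$:
\begin{itemize}
\item[$\mathbf N(K)$:] every compact object of $\CD$ that lies in $\CD^K$ is Noetherian.
\end{itemize}

\ssec{The Iwahori level}
We first note that a subobject $N$ of an object of the heart of $\CD^K$ is again $K$-equivariant. Indeed, $\Gamma(N)$ is a submodule of a $K$-integrable module. So the cone of $\Av^K_*N\to N$ is a bounded below object killed by $\Gamma$, and it vanishes by Main Theorem~\ref{main loc}. Thus it does not matter whether the Noetherian property is tested in $\CD^K$ or in $\CD$.

We use the following result of \cite[Sect.\ 3.5]{BL}, which rests on \cite{Bez}. The compact objects of $\CD^{I^0}$ carry a bounded t-structure whose connective objects are the $J$-connective ones. Its heart is the category of equivariant coherent modules over a coherent sheaf of algebras on the Springer resolution of $\cG$. In particular, this heart is Noetherian.

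By Lemma~\ref{R infty}(c), the coconnective objects of that t-structure lie in $\CD^{\geq0}$. So its ind-extension is the new t-structure on $\CD^{I^0}$, and $\mathbf N(I^0)$ holds.

\ssec{Depth zero}
Let $K=K_{x,0+}$, $L=L_x$ and $\CB=P_x/I$. We use the notation of Sect.~\ref{ss reductive} for the action of $L$ on $\CD^K$. Let $A=\Sym(\ft)$, and let $A_{(0)}$ be its localization at the origin. Set
$$\Theta(X)=\Phi_X\Bigl((U/U\fn)\underset{A}\otimes A_{(0)}\Bigr)\in\CD^{I^0}.$$
The functor $\Phi_X$ is defined using the vector fields of left translation on $L$. Those of right translation commute with them and make $\Theta(X)$ a $U$-module. Thus $\Theta$ is a functor $\CD^K\to(\CD^{I^0})_U$.

\begin{lem}\label{Theta}
The functor $\Theta$ is exact and conservative.
\end{lem}

\begin{proof}
It is right exact because $\sA_L$ is exact. For $\nu\in\ft^*(k')$, the fiber $k'_\nu\otimes_A\Theta(X)$ is $\Phi_X(M_\nu)$ if $\nu$ is a point of $\Spec A_{(0)}$, and is zero otherwise. Every point of $\Spec A_{(0)}$ is regular dominant. So left exactness follows from Proposition~\ref{reductive} and Lemma~\ref{Cousin}.

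Suppose that $\Theta(X)=0$. Then $\Phi_X(M_0)=0$. If $\nu$ is a regular dominant character of $T$, then $M_\nu$ is a translate of $M_0$, so $\Phi_X(M_\nu)=0$ by \eqref{tensor}. If $\nu$ is not a character of $T$, then again $\Phi_X(M_\nu)=0$. Indeed, this object of $\CD_{k'}$ is $(I,\nu)$-equivariant, and every $I$-orbit has a $T$-fixed point. Proposition~\ref{reductive} for the class $\{0\}$ now gives $X=0$.
\end{proof}

\sssec{}
Each $P_x$-orbit in $\Fl$ has the form $P_x\times^I\Fl_w$, where $K$ acts transitively on $\Fl_w$. Hence $\CD^K$ is generated by the compact objects $\CK\star j_{w,*}$, with $\CK$ a coherent D-module on $\CB$.

We claim that $\Theta(\CK\star j_{w,*})$ is compact in $(\CD^{I^0})_U$. Since $\Theta$ commutes with right convolution, it suffices to treat $\Theta(\CK)$, which is supported on $\CB$. Filtering by Schubert cells, we need to show that its $!$-fiber at each $T$-fixed point $b\in\CB$ is a perfect complex of $U$-modules.

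After inversion on $L$, this fiber is, up to a shift, the localization of the $A$-module
$$\Gamma(L/N_L,\,p_*q^!\CK)$$
at a maximal ideal. Here $q(g)=gb$, and $p:L\to L/N_L$ is the projection. Up to a shift, $p_*q^!\CK$ is the pull-back from $\CB$ of $\CK'=\CK\star j_{v,*}$, where $v$ is the position of the base point relative to $b$. The complex $\CK'$ is coherent by (D1). The sections of its pull-back form the direct sum
$$\bigoplus_\nu\Gamma(\CB,\CK'\otimes\CO(\nu))$$
over the characters of $T$, and $A$ acts on different summands by different characters. Localization keeps at most one summand. Each summand is bounded with finitely generated cohomologies over $U$, which proves the claim.

By $\mathbf N(I^0)$ and Lemma~\ref{Hilbert}, compact objects of $(\CD^{I^0})_U$ are Noetherian. Together with Lemma~\ref{Theta}, this gives $\mathbf N(K_{x,0+})$.

\ssec{Positive depth}
Let $r>0$, $K=K_{x,r+}$ and $V=V_{x,r}$. Assume $\mathbf N(K_{y,s+})$ for all $y$ and all $s<r$.

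\sssec{}\label{sss M}
Consider the category $\CM=(\CD^K)^{V,w}$. By Proposition~\ref{R S}, it has a t-structure for which the forgetful functor to $\CD^K$ is exact. The discrepancy between the weak equivariance and the infinitesimal action of $V$ makes $\CM$ linear over $A=\Sym(V)=\CO(V^*)$. For a subspace $V'\subset V$, the objects supported on $(V')^\perp$ are strongly $V'$-equivariant as objects of $\CD^K$.

We claim that $\CM^{\leq0}$ is generated by compact objects. Let $\CF\in\CS$ come from $(\CD^{K'})^{I/K',w}$, where $K'\subset K$. Let $\CF_K$ be the homology complex of $\on{Lie}(K/K')$ with coefficients in $\CF$, for the same kind of discrepancy action. This is an object of $\CM$, and
$$\RHom_\CM(\CF_K,M)=R\Gamma\bigl(K_{x,r}/K',\RHom_\CD(\CF,M)\bigr).$$
So $\CF_K$ is compact. A complex of representations of a unipotent group is in degrees $>0$ if and only if its derived invariants are. Since $\CS$ generates $\CD^{\leq0}$, the objects $\CF_K$ generate $\CM^{\leq0}$.

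The $\CF_K$ also generate $\CM$, and their images in $\CD^K$ are compact generators of $\CD^K$. (With $K_{x,r}$ replaced by $K$, the formula shows this for $r=0$ as well.) Moreover, $\CD^K$ is the category of $\CO(V)$-modules in $\CM$, and the forgetful functor $\CM\to\CD^K$ becomes $M\mapsto\CO(V)\otimes M$. By Lemma~\ref{Hilbert} it preserves Noetherian objects. It is therefore enough to show that every compact $X\in\CM$ is Noetherian.

\sssec{}
For semistable $\chi$, the fiber $k'_\chi\otimes_AX$ vanishes by Lemma~\ref{D tame}. By Lemma~\ref{Cousin} for the class $\{0\}$, the object $X$ is supported on the unstable locus. Being compact, it is a retract of $X\otimes_AE$, where $E$ is a Koszul complex supported on that locus.

By Lemma~\ref{HM}, the unstable locus is a finite union of sets $L_x\cdot Z_0$, where $Z_0=(K_{y,s+}/K)^\perp$ and $s<r$. The subspace $Z_0$ is $I$-stable. So $L_x\cdot Z_0$ is the image of the closed subvariety
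$$\wt Z=P_x\times^IZ_0\subset\CB\times V^*,\qquad\CB=P_x/I.$$
By d\'evissage on $E$, it remains to verify the hypothesis of Proposition~\ref{descent} for $\wt Z$.

Cover $\CB$ by affine open sets $S$ that admit lifts $g\in P_x(S)$. The element $g^{-1}$ acts on $\CM_S$ by an exact equivalence. It takes objects supported on $\wt Z$ to objects supported on $S\times Z_0$. A compact object with the latter support is compact and $K_{y,s+}$-equivariant as an object of $\CD_S$. It therefore lies in the thick subcategory generated by the objects $\CO(S)\otimes\CG$, with $\CG\in\CD^{K_{y,s+}}$ compact. These are Noetherian by the inductive assumption and Lemma~\ref{Hilbert}. Since $\CM_S\to\CD_S$ is exact and conservative, the hypothesis holds, and $\mathbf N(K)$ follows.

\ssec{End of the proof of Main Theorem~\ref{main noeth}}
Compact objects have finite level, so by Lemma~\ref{induction} they are all Noetherian. By (D2) they are bounded. It remains to show that a bounded Noetherian object $X$ is compact.

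If $X\in\CD^{\leq i}$, there is a map to $X$ from a compact object of $\CD^{\leq i}$ that is surjective on $H^i$. Its cone is Noetherian and lies in $\CD^{\leq i-1}$. Repeating this, we obtain for each $m$ a triangle
$$X'\to C\to X,$$
with $C$ compact and $X'\in\CD^{<-m}\subset\CD^{<-m}_\old$. For $m$ large, (D2) gives $X\in\CD^{\geq-m}_\old$. Then $X$ is an old truncation of $C$, and so is compact. \qed

\ssec{Proof of Corollary~\ref{cor noeth}}
By Main Theorem~\ref{main loc}, $\hg_\crit\md_\nilp$ is the category of $\fr_*\CO$-modules in the new heart. Hence $\hg_\crit\md_\sigma$ is the category of modules in the new heart over the direct image of $\BC$ under $\fr(\sigma):\on{pt}\to\CY$.

This map factors through $\check\fn$. So the algebra in question is a quotient of the pull-back of $\CO(\cB)$ from $\on{pt}/\cB$ to $\CY$. By Main Theorem~\ref{main noeth}, the new heart is generated by Noetherian objects. Now apply Lemma~\ref{Hilbert}, with $\on{Rep}(\cB)$ acting as in (D3). \qed

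\bigskip
\centerline{\bf\large Part III: Categories with a group action}

\section{Proof of the comparison theorem}\label{s comparison}

In this section we show how to test membership in a stable class, first for a vector group and then for a reductive group. Theorem~\ref{comparison} will follow by induction on the depth.

\ssec{Fibers}
Let $\CR\subset\CE$ be a coconnective class.

\sssec{}\label{sss formal}
Suppose that $\CR$ is $H$-stable. For a closed subgroup $H'$ we have
$$\sA_H(\sA_{H'}(X))\simeq\CO(H')\otimes\sA_H(X),$$
so $\CR$ is $H'$-stable. Averaging commutes with the forgetful functor $\CE_{k'}\to\CE$, so $\CR_{k'}$ is stable for $H_{k'}$. Finally, $\sA_H(gX)\simeq\sA_H(X)$ for $X\in\CE_{k'}$ and $g\in H(k')$. Hence $H(k')$ preserves $\CR_{k'}$.

\sssec{}
Let $A$ be a polynomial algebra in finitely many variables. For a $k'$-point $\chi$ of $\Spec A$, let $k'_\chi$ be the corresponding $A$-module. Let $h(\chi)$ be the height of the prime ideal $\mathfrak p=\ker\chi$.

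\begin{lem}\label{Cousin}
An object $M\in\CE_A$ lies in $\CR_A$ if and only if $(k'_\chi\otimes_AM)[-h(\chi)]\in\CR$ for every $\chi$.
\end{lem}

\begin{proof}
By Lazard's theorem, tensoring with a flat module preserves $\CR_A$. The module $k'_\chi$ has a flat resolution of length $h(\chi)$. This gives one implication.

Conversely, the residue field of $\mathfrak p$ is a direct summand of $k'_\chi$. The injective hull of $A/\mathfrak p$ is a filtered union of finite extensions of copies of this field. The minimal injective resolution of $A$ is finite, and its $i$-th term is the sum of these hulls over the primes of height $i$. Tensoring it with $M$, we find that $M\in\CR_A$.
\end{proof}

\ssec{Reductive groups}\label{ss reductive}
Let $L$ be a connected reductive group with Borel subgroup $TN_L$. Put $\fn=\on{Lie}(N_L)$ and $U=U(\fl)$. Suppose that $L$ acts strongly on $\CE$.

Objects of $\CE^{L,w}$ are the same as $L$-equivariant functors $\fl\md\to\CE$. The weak averaging of $X\in\CE$ corresponds to the functor
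$$\Phi_X(Q)=\sA_L(X)\underset{U}\otimes Q.$$
For a finite-dimensional representation $F$ of $L$, the projection formula gives
\begin{equation}\label{tensor}
\Phi_X(F\otimes Q)\simeq\Phi_X(Q)^{\oplus\dim F}.
\end{equation}

For $\nu\in\ft^*(k')$, let $M_\nu$ be the Verma module over $k'$ with highest weight $\nu$. It is $N_L$-equivariant, and hence so is $\Phi_X(M_\nu)$. We call $\nu$ \emph{dominant} if $\langle\nu+\rho,\check\alpha\rangle\notin\BZ_{<0}$ for all positive coroots $\check\alpha$. We call it \emph{regular dominant} if these numbers are also non-zero.

\begin{prop}\label{reductive}
Let $\CR\subset\CE$ be $L$-stable. Then $X\in\CR$ if and only if $\Phi_X(M_\nu)[-h(\nu)]\in\CR$ for all regular dominant $\nu$.
\end{prop}

\begin{proof}
The class $\Sigma=\Phi_X^{-1}(\CR)\subset\fl\md$ is $L$-stable. By \eqref{tensor}, it is closed under tensoring with finite-dimensional representations of $L$. We have $X\in\CR$ if and only if $U\in\Sigma$.

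Let $U_\nu$ be the quotient of $U\otimes k'$ by the central character of $M_\nu$. The algebra $U$ is free over its center, and the map from $\ft^*$ to the spectrum of the center is finite and surjective. So Lemma~\ref{Cousin} for the center shows that
\begin{equation}\label{center}
U\in\Sigma\iff U_\nu[-h(\nu)]\in\Sigma\ \text{ for all dominant }\nu.
\end{equation}

The $U_\nu$-module $\sA_L(M_\nu)$ consists of the sections over $L$ of the family of translates of $M_\nu$. This family is pulled back from the flag variety $\CB$ of $L$, where it is the sheaf $\mathfrak D_\nu$ of twisted differential operators. We use two results of \cite{BB}.

First, for regular dominant $\nu$ the localization functor $Q\mapsto Q\otimes_{U_\nu}\mathfrak D_\nu$ on right modules is exact. Since $L$ is affine, this means that $\sA_L(M_\nu)$ is flat over $U_\nu$. Therefore $U_\nu[-h(\nu)]\in\Sigma$ implies $\sA_L(M_\nu)[-h(\nu)]\in\Sigma$, and hence $M_\nu[-h(\nu)]\in\Sigma$. This proves the ``only if'' part.

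Second, $R\Gamma(\CB,\mathfrak D_\nu)=U_\nu$ for every $\nu$. Thus $U_\nu$ is the $T$-invariant summand of the Chevalley cochain complex of $\fn$ with coefficients in $\sA_L(M_\nu)$, where the Borel subgroup acts along the fibers of $L\to\CB$. The terms of this complex are sums of copies of $\sA_L(M_\nu)$, placed in degrees $\geq0$. Therefore $M_\nu[-h(\nu)]\in\Sigma$ implies $U_\nu[-h(\nu)]\in\Sigma$.

Now let $\nu$ be dominant. Then $\nu+2\rho$ is regular dominant, and $h(\nu+2\rho)=h(\nu)$. By the translation principle \cite[Theorem 7.6]{Hu}, $M_\nu$ is a direct summand of $F\otimes M_{\nu+2\rho}$ for a suitable $F$. So the condition in the proposition implies $M_\nu[-h(\nu)]\in\Sigma$ for all dominant $\nu$. By the previous paragraph and \eqref{center}, it implies $U\in\Sigma$.
\end{proof}

\ssec{Proof of Theorem~\ref{comparison}}
We apply Lemma~\ref{induction} to the property $\CR\cap\CC^K\subset\CR'$.

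Let $X\in\CR\cap\CC^{K_{x,0+}}$. By Proposition~\ref{reductive} for $L_x$ and $\CR$, the objects $\Phi_X(M_\nu)[-h(\nu)]$, with $\nu$ regular dominant, lie in $\CR\cap\CC^{I^0}$. They therefore lie in $\CR'$. The same proposition for $\CR'$ gives $X\in\CR'$.

Now let $X\in\CR\cap\CC^{K_{x,r+}}$ with $r>0$, and put $V=V_{x,r}$. The algebra $A=\Sym(V)\subset D_V$ of invariant differential operators acts on $\sA_V(X)$. For $\chi\in V^*(k')$ set
$$X_\chi=(k'_\chi\otimes_A\sA_V(X))[-h(\chi)]\in\CC_{k'}.$$
This is a shifted convolution of $X$ with an exponential D-module on $V$. With the appropriate sign convention it is $(K_{x,r},\chi)$-equivariant. By Sect.~\ref{sss formal} and Lemma~\ref{Cousin}, $X_\chi\in\CR_{k'}$, and it is enough to prove that $X_\chi\in\CR'_{k'}$ for all $\chi$.

If $\chi$ is semistable, then $X_\chi=0$ by tameness. Otherwise, take $g$, $y$ and $s$ from Lemma~\ref{HM}. The object $gX_\chi$ lies in $\CR_{k'}$ and is $K_{y,s+}$-equivariant. By the inductive assumption it lies in $\CR'_{k'}$, and hence so does $X_\chi$. \qed

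\section{Noetherian objects}\label{s descent}

In this section we prove the two general results used in Sect.~\ref{s noeth}.

\ssec{The basis theorem}
The first is a form of Hilbert's theorem.

\begin{lem}\label{Hilbert}
Let $N$ be a Noetherian object of a $\BC$-linear Grothendieck category. Then the $R$-module $R\otimes N$ is Noetherian in each of the following cases.

\noindent{\em(i)} $R$ is the enveloping algebra of a finite-dimensional Lie algebra.

\noindent{\em(ii)} The representations of a connected solvable group $H$, possibly trivial, act on the category by exact functors, and $R$ is a finitely generated commutative algebra in $\on{Rep}(H)$.
\end{lem}

\begin{proof}
In case (ii) we may assume that $R=\Sym(F)$ with $F$ finite-dimensional. Choose a basis of $F$ adapted to an $H$-stable flag; in case (i), choose any basis of the Lie algebra. Order the monomials $a\in\BZ_{\geq0}^m$ by degree and then lexicographically. This filters $R\otimes N$, with quotients that are twists of $N$ by characters.

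After untwisting, a submodule $M$ has leading terms $\on{lt}_a(M)\subset N$, and $\on{lt}_a(M)\subset\on{lt}_{a+b}(M)$. Given a strictly increasing chain $M_i$, choose $a_i$ with $\on{lt}_{a_i}(M_i)\neq\on{lt}_{a_i}(M_{i+1})$. By Dickson's lemma, some subsequence of the $a_i$ is non-decreasing in every coordinate. Along it, the subobjects $\on{lt}_{a_i}(M_i)$ of $N$ increase strictly, which is impossible.
\end{proof}

\ssec{Descent along projective morphisms}
Let $A$ be a polynomial algebra in finitely many variables. Let $\CM$ be an $A$-linear DG category with a t-structure such that $\CM^{\leq0}$ is generated by compact objects.

\begin{prop}\label{descent}
Let $\BP$ be a smooth projective variety, and let $\wt Z\subset\BP\times\Spec A$ be a closed subset with image $Z\subset\Spec A$. Suppose that $\BP$ has a finite cover by affine open sets $S$ such that every compact object of $\CM_S$ supported on $\wt Z$ is Noetherian. Then $X\otimes_AE$ is Noetherian for every compact $X\in\CM$ and every finitely generated $A$-module $E$ supported on $Z$.
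\end{prop}

The proof occupies the rest of the section.

\sssec{Reductions}
By Noetherian induction and d\'evissage, we may assume that $Z$ is integral, that $E=\CO(Z)$, and that the assertion is known for modules with smaller support. Replacing $\wt Z$ by a closed subvariety, we may also assume that $\wt Z$ is integral and generically finite over $Z$.

Fix an ample line bundle $\CO(1)$ on $\BP$. Choose $f\in A$, non-zero on $Z$, with the following properties: the open set $\wt Z_f$ lies over one of the sets $S$; it is finite and free over $Z_f$; and $\CO(1)$ is trivial on it.

The category $\CM\otimes_A\QCoh(\wt Z)$ has a t-structure defined locally on $\wt Z$. By hypothesis, $C\otimes_A\CO_{\wt Z}(m)$ is Noetherian on each chart for every compact $C\in\CM$. We write $H^j(\wt Z,-)$ for the cohomologies of its direct image functor to $\CM$. They are computed by a finite \v Cech complex.

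\sssec{Step 1}
We claim that if $\CG$ is an object of the heart that is Noetherian on each chart, then $H^j(\wt Z,\CG(n))=0$ for $j>0$ and $n\gg0$. We argue by descending induction on $j$.

By ampleness and the assumption on $\CM^{\leq0}$, there is a map $\CG'\to\CG$ that is surjective on $H^0$, where $\CG'$ is a finite sum of objects $C\otimes_A\CO_{\wt Z}(-m)$ with $C$ compact and connective. The direct image of $\CG'(n)$ is connective for $n\gg0$, by the ordinary Serre theorem.

The fiber $\CG''$ of this map is connective, and is Noetherian on each chart. By the inductive assumption, applied to finitely many of its cohomologies, $H^{j+1}(\wt Z,\CG''(n))=0$ for $n\gg0$. The claim follows from the long exact sequence.

\sssec{Step 2}
We claim that, for every compact $X$ and every $i$, the $f$-power torsion of $H^i(X\otimes_A\CO(Z))$ is killed by a fixed power of $f$.

For $n\gg0$, the complex $E_n=R\Gamma(\wt Z,\CO(n))$ is a finitely generated $\CO(Z)$-module. Apply Step 1 to the cohomologies of $X\otimes_A\CO_{\wt Z}$. For $n\gg0$ we find that $H^i(X\otimes_AE_n)$ embeds into the product, over the charts, of the sections of $H^i(X\otimes_A\CO_{\wt Z}(n))$. These are Noetherian, so their $f$-power torsion is bounded.

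The module $E_n[f^{-1}]$ is free and non-zero over $\CO(Z_f)$. So there are maps $\CO(Z)\to E_n\to\CO(Z)$ whose composition is a power of $f$. The claim follows.

\sssec{Step 3}
Put $Y=X\otimes_A\CO(Z)$, and let $N\subset H^i(Y)$ be any subobject. We will show that $N$ is finitely generated.

The pull-back of $N[-i]$ along $\tau^{\leq i}Y\to H^i(Y)[-i]$ is a filtered colimit of compact objects $C\in\CM^{\leq i}$. So $N$ is the directed union of the finitely generated subobjects
$$N_C=\on{im}\bigl(H^i(C)\to H^i(Y)\bigr).$$
After the faithfully flat extension $\CO(Z_f)\to\CO(\wt Z_f)$, the object $H^i(Y)[f^{-1}]$ becomes a localization of a Noetherian one. Hence $N_C[f^{-1}]=N[f^{-1}]$ for some $C$.

Let $X'$ be the cone of the $\CO(Z)$-linear map $C\otimes_A\CO(Z)\to Y$. It is compact in $\CM$, because $A$ is regular. Being an $\CO(Z)$-module, it is a retract of $X'\otimes_A\CO(Z)$.

The quotient $N/N_C$ is an $f$-power torsion subobject of $H^i(X')$. By Step 2 it is killed by some $f^m$. It is therefore a subquotient of $H^{i-1}$ of the cone of $f^m:X'\to X'$. This cone is a retract of $X'\otimes_A(\CO(Z)/f^m)$, which is Noetherian by the inductive assumption. Thus $N/N_C$ is finitely generated, and so is $N$. \qed

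\end{document}
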